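\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\out}{\mathrm{out}}
\title{Proof of a Supersolid Phase of Correlated Bosons\\ in an Optical Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dipolar atoms in optical lattices realize the extended Bose-Hubbard model,
for which Gutzwiller theory and simulations predict a supersolid. We prove
that this phase exists in the full quantum model with on-site and
nearest-neighbor repulsion. At large but fixed filling, Bose-Einstein
condensation and spontaneous checkerboard order coexist in the thermodynamic
limit. This holds in the ground state in dimensions $d\ge2$, and at positive
temperature for $d\ge3$. As the filling grows, the condensate weights at
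$\mathbf k=0$ and $\mathbf k=(\pi,\dots,\pi)$ and the sublattice imbalance
approach their mean-field values, uniformly in the volume. Condensation in
the ordinary Bose-Hubbard model at large filling is a special case. The
proof does not use reflection positivity.
\end{abstract}

Supersolids have been created in dipolar gases \cite{droplets}, and magnetic
atoms in optical lattices now realize Hubbard models with off-site
interactions, including their insulating crystals \cite{lattice}. These
experiments return us to a basic question about lattice bosons: can a
short-range repulsion produce a supersolid (SS), in which a condensate
coexists with a spontaneous density modulation? Kovrizhin, Pai and Sinha
\cite{kps} obtained such a phase from the Gutzwiller ansatz, between the
charge density wave (CDW) and the uniform superfluid (SF). A product
wavefunction, however, leaves out the long-wavelength phase fluctuations and
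the domain walls that could destroy the two orders.

The model in question is the extended Bose-Hubbard model (eBHM),
\begin{equation}\label{H}
H=-t\sum_{\av{xy}}(a_x^\dagger a_y+a_y^\dagger a_x)
+\frac U2\sum_x n_x(n_x-1)+V\sum_{\av{xy}}n_xn_y-\mu\sum_xn_x .
\end{equation}
The sites form a periodic hypercubic lattice $\Lambda$ of even side $L$ and
coordination number $z=2d$. Each nearest-neighbor bond $\av{xy}$ is counted
once, and the occupations $n_x=a_x^\dagger a_x$ are unrestricted. In this
letter we prove that (\ref{H}) has a SS phase, and we determine its order
parameters at large filling. We set $t=1$, keep $\mu>-z$ and $v=V/U\ge0$
fixed, and take $U$ small but independent of $L$. The filling is then of
order $\rho=1/U$, and we write $\nu_x=n_x/\rho$. Brackets denote the Gibbs
state at temperature $T=1/\beta$. The ground state is its limit $T\to0$ at
fixed $L$.

To state the result we first need the mean-field densities. Write
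$H=\sum_{\av{xy}}h_{xy}$, sharing each on-site term equally among its $z$
bonds. The substitution $a_x\to\sqrt{\rho\nu_x}$ turns the normal-ordered
$h_{xy}$ into $\rho\,e(\nu_x,\nu_y)$, where
\begin{equation}\label{e}
e(\nu,\nu')=\frac{(\nu+\nu'-\mu)^2}{2z}+\Big(v-\frac1z\Big)p^2-2p+\text{const},
\qquad p=\sqrt{\nu\nu'} .
\end{equation}
We add a constant to $H$ so that $\min e=0$. If
\begin{equation}\label{ss}
\mu\,(2dV-U)>4d\,t\,U ,
\end{equation}
then $e$ is a sum of two squares. It vanishes exactly when
$\{\nu,\nu'\}=\{\nu_A,\nu_B\}$, with
\begin{equation}\label{AB}
\nu_{A,B}=\frac\mu2\Big(1\pm\sqrt{1-\kappa^2}\Big),\qquad
\kappa=\frac{4d\,t\,U}{\mu(2dV-U)}\in(0,1).
\end{equation}
If (\ref{ss}) fails, $e$ has no critical point with $0<p<(\nu+\nu')/2$ and no
minimum with $p=0$. Its only minimum is then $\nu_A=\nu_B=(\mu+z)/(1+zv)$,
and we put $\kappa=1$. Let $\nu^+$ be the pattern with $\nu_A$ on even sites
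and $\nu_B$ on odd sites, and let $\nu^-$ be the opposite pattern. Our result
is the following.

\medskip
\noindent\emph{Fix $d\ge2$, $v\ge0$, $\mu>-z$, $T_0>0$ and $\epsilon>0$. There
are $U_0>0$ and $L_0$ such that, for $0<U\le U_0$, all even $L\ge L_0$ and all
sites $x,y$,}
\begin{gather}
\Big\langle\min_{\sigma=\pm}\big(|\nu_x-\nu_x^\sigma|+|\nu_y-\nu_y^\sigma|\big)
\Big\rangle\le\epsilon ,\label{dlro}\\
\Big|\,U\av{a_x^\dagger a_y}-\frac12\sum_{\sigma=\pm}
\sqrt{\nu_x^\sigma\nu_y^\sigma}\,\Big|\le\epsilon .\label{odlro}
\end{gather}
\emph{This holds for $0\le T\le T_0$ if $d\ge3$, and for $0\le T\le1/L$ if
$d=2$.}
\medskip

Equation (\ref{dlro}) says that arbitrarily distant sites choose the
\emph{same} checkerboard, and (\ref{odlro}) is off-diagonal long-range order.
Let $N$ be the mean particle number, $\mathbf Q=(\pi,\dots,\pi)$, and
$n(\mathbf k)=L^{-d}\sum_{x,y}e^{i\mathbf k\cdot(x-y)}\av{a_x^\dagger a_y}$.
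Averaging over $x$ and $y$ gives
\begin{equation}\label{obs}
\frac{n(0)}N\simeq\frac{1+\kappa}2,\qquad
\frac{n(\mathbf Q)}N\simeq\frac{1-\kappa}2,\qquad
\frac{\av{|N_{\rm even}-N_{\rm odd}|}}N\simeq\sqrt{1-\kappa^2},
\end{equation}
with errors that vanish as $U\to0$ uniformly in $L$. Thus, wherever
(\ref{ss}) holds, the infinite system is a supersolid for every sufficiently
small $U>0$. Elsewhere, including $V=0$, it is a condensate with no
modulation at leading order.

The mean-field values themselves are not new. The Gutzwiller phase diagram of
Ref.~\cite{kps} was extended to stronger $V$ and to fixed densities in
Refs.~\cite{iskin,kimura}, and quantum Monte Carlo studies find the SS in two
and three dimensions \cite{qmc}. To our knowledge, its existence had not been
proved. Rigorous expansions treat insulating phases at small hopping
\cite{ps}. Reflection positivity gives condensation of hard-core bosons at
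half filling \cite{kls}, also when a density modulation is imposed by an
external potential \cite{alssy}. For soft-core bosons with $V=0$, the
Gutzwiller energy was recently shown to be exact at infinite coordination
number \cite{fpp}, and its minimizers have been classified \cite{flpp}. These
two results do not give long-range order in a fixed dimension.

Closest in method are the recent proofs of condensation in the dilute
three-dimensional continuum gas \cite{openai}. They move particles along a
random spatial route and bound a second moment by the encounters of two
routes. That idea has its origin in Refs.~\cite{bpp,paths}, and we borrow it.
Here we insert an entire worldline in space-time and control the encounters
by free energies. This also covers two-dimensional ground states, and it
works on top of a crystal. Long-range pairing and staggered density
correlations have also been proved recently for the strongly attractive
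half-filled Hubbard model \cite{neel}. There they are components of one order
parameter, related by a continuous symmetry. No symmetry relates the two
orders of the eBHM.

\medskip
The proof proceeds in three stages. We first bound the probability of an
unfavorable density pattern, then deduce the crystalline order, and finally
establish phase coherence. It is enough to treat $0<T\le T_0$. Constants
$C,c>0$ may depend on $d,v,\mu,T_0$ and on auxiliary parameters already fixed.
They never depend on $\rho$, $L$, $T$, or the sites and sets involved, and
limits $\rho\to\infty$ are uniform in the same sense. The on-site repulsion
makes all the traces below converge.

We use four standard tools. The first is the worldline expansion
$Z=\Tr e^{-\beta H}=\int d\omega\,w(\omega)$. Here $\omega$ is a
$\beta$-periodic trajectory $n(s)$ of occupation numbers, and $d\omega$ sums
over the initial state and the jumps and integrates over the jump times. With
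$E(n)$ the diagonal part of $H$,
\begin{equation}\label{w}
w(\omega)=e^{-\int_0^\beta E(n(s))\,ds}\prod_{\text{jumps }x\to y}
\sqrt{n_x^{\rm before}\,n_y^{\rm after}} .
\end{equation}
The next two are the Peierls-Bogoliubov and H\"older inequalities for the
free energy $F(A)=-T\ln\Tr e^{-\beta A}$,
\begin{gather}
F(A)\le F(B)+\av{A-B}_B ,\label{pb}\\
\Big|\Tr\prod_jB_je^{-s_jA_j}\Big|\le e^{-\sum_js_jF(A_j)}
\quad\text{if }\|B_j\|\le1,\ s_j\ge0,\ \sum_js_j=\beta .\label{holder}
\end{gather}
The last is the Berezin-Lieb inequality for coherent states $|\alpha\rangle$
of some of the modes \cite{lsy}. If
$A=\int d\alpha\,|\alpha\rangle\langle\alpha|\otimes A(\alpha)$, with
$d\alpha=\prod_xd^2\alpha_x/\pi$, then
$\Tr e^{-\beta A}\le\int d\alpha\,\Tr e^{-\beta A(\alpha)}$. The operator
$A(\alpha)$ on the remaining modes is called the upper symbol.

We begin with a moment bound that survives local changes of the Hamiltonian.
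On any subset of $\Lambda$ consider
\[
A=-\sum_{\av{xy}} t_{xy}(a_x^\dagger a_y+a_y^\dagger a_x)
-\sum_x j_x(a_x+a_x^\dagger)+E_A(n),
\]
with $0\le t_{xy}\le2$, $|j_x|\le K\sqrt\rho$ and $E_A$ of at most quadratic
growth. Assume $E_A(n)-E_A(n-1_x)\ge n_x/(2\rho)-K$, where $1_x$ is one
particle at $x$. The Gibbs weights satisfy $p_i\ln(p_i/p_j)\ge p_i-p_j$.
Multiplying by $|\langle j|a_x|i\rangle|^2$ and summing gives
$\av{a_x^\dagger[A,a_x]}_A\ge-T$. At a site where $\av{n_x^2}_A$ takes its
largest value $\bar n^2$, this implies
$\bar n^2/(2\rho)\le T_0+(K+2z)\bar n+K\sqrt{\rho\bar n}$. Hence, for
$\rho\ge1$,
\begin{equation}\label{mom}
\av{n_x^2}_A\le C(K)\rho^2\quad\text{for all }x .
\end{equation}
Besides $H$, we shall need the perturbed Hamiltonians
\begin{equation}\label{HX}
H_X=H-\sum_{x\in X}\Big(\frac{g\,n_x}\rho+\frac\lambda{n_x+1}\Big),
\qquad X\subset\Lambda,
\end{equation}
with fixed $g,\lambda\ge0$. Since $-\lambda/(n+1)$ increases with $n$, the
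bound (\ref{mom}) holds for $H_X$ with a constant independent of $g$ and
$\lambda$ once $\rho\ge g$.

\medskip
We now estimate the probability of a density pattern on a set
$S\subset\Lambda$. A bond is \emph{cut} if exactly one of its ends lies in
$S$, and $\partial S$ is the set of these ends. Substituting
$a_x\to\sqrt{\rho\nu_x}$ on $S$ turns the bonds inside $S$ into the number
$\rho\,\cE_S(\nu)$, where $\cE_S=\sum_{\av{xy}\subset S}e(\nu_x,\nu_y)$. The
other bonds, with the perturbation (\ref{HX}) outside $S$, form an operator
$H_\out(\nu)$ on $\Lambda\setminus S$. It depends on $\nu$ only through
$\partial S$, and we denote its free energy by $F_\out(\nu)$. A coherent trial
state on $S$ gives
\begin{equation}\label{trial}
F(H_X)\le F_\out(\nu)+\rho\,\cE_S(\nu)\quad\text{for every }\nu .
\end{equation}
Let $P$ be the distribution of the occupations in the Gibbs state of $H_X$.
The estimate we need is the following.

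\medskip
\noindent\emph{Given $K,\varepsilon>0$, there are $\tau,\delta>0$ such that
the following holds for large $\rho$. Let $S$ and $X$ be arbitrary, let
$\bar\nu\in[0,K]^{\partial S}$, and let $f\le\cE_S$ be a function on
$[0,\infty)^S$ with $|f(\nu)-f(\nu')|\le K\|\nu-\nu'\|_1$. Then, for any
number $f_0$,}
\begin{equation}\label{ld}
P\big(f(\nu)\ge f_0,\ |\nu_y-\bar\nu_y|\le\delta\text{ on }\partial S\big)
\le e^{-\tau[F_\out(\bar\nu)+\rho f_0-F(H_X)-\varepsilon\rho|S|]} .
\end{equation}

To prove it, we first control the dependence on the boundary values. On a cut
bond with $y\in S$ and $x\notin S$, completing squares gives, for
$0<\varepsilon_1\le1/(4z)$,
\begin{align*}
\sqrt\rho\,(\sqrt{\nu_y}-\sqrt{\bar\nu_y})(a_x+a_x^\dagger)
&\le\varepsilon_1n_x+\rho|\nu_y-\bar\nu_y|/\varepsilon_1,\\
v(\bar\nu_y-\nu_y)n_x
&\le\varepsilon_1n_x^2/\rho+v^2K\rho|\nu_y-\bar\nu_y|/(4\varepsilon_1).
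\end{align*}
The on-site energy of $y$ decreases by at most $C\rho|\nu_y-\bar\nu_y|$ when
$\bar\nu_y$ is replaced by $\nu_y$. By (\ref{pb}) and (\ref{mom}),
subtracting $\varepsilon_1\sum_{\rm cut}(2n_x+n_x^2/\rho)$ from
$H_\out(\bar\nu)$ lowers its free energy by at most $C\varepsilon_1\rho|S|$,
with $C$ independent of $\varepsilon_1$. Fixing $\varepsilon_1$ small, we
obtain a constant $\eta$ such that, for all $\nu$ and $\rho\ge v/\varepsilon_1$,
\begin{equation}\label{bdry}
F\Big(H_\out(\nu)-\frac v\rho\sum_{\rm cut}n_x\Big)\ge F_\out(\bar\nu)
-\eta\rho\sum_{y\in\partial S}|\nu_y-\bar\nu_y|-\frac\varepsilon4\rho|S| .
\end{equation}

Put $\delta=\varepsilon/(4\eta)$ and introduce the penalty
\[
W=\rho\,(f_0-f(\nu))_++\eta\rho\sum_{y\in\partial S}
(|\nu_y-\bar\nu_y|-\delta)_+ ,
\]
where $(\cdot)_+$ is the positive part. The event in (\ref{ld}) is $W=0$. A
jump changes $W$ by at most $2(K+\eta)$, and only if it touches $S$. So a
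trajectory with $W=0$ at time $0$, and with $r$ such jumps in $[0,\tau]$,
satisfies $\int_0^\tau W\,ds\le2(K+\eta)\tau r$. Let $H_1$ be $H_X+W$ with the
hopping on all bonds touching $S$ multiplied by $e^{2(K+\eta)\tau}$. For
$\tau\le1/T_0$, Eqs.~(\ref{w}) and (\ref{holder}) give
\begin{equation}\label{slice}
P(W=0)\le\frac{\Tr e^{-(\beta-\tau)H_X}e^{-\tau H_1}}{\Tr e^{-\beta H_X}}
\le e^{-\tau[F(H_1)-F(H_X)]} .
\end{equation}
Let $H_2=H_X+W+\tau N_S$, with $N_S=\sum_{x\in S}n_x$. By (\ref{pb}) and
(\ref{mom}), $F(H_2)\le F(H_1)+C\tau\rho|S|$ for all small $\tau$. We fix
$\tau$ so that this error is at most $\varepsilon\rho|S|/4$.

It remains to bound $F(H_2)$ from below. Let $\widetilde W$ be the operator
whose upper symbol is $W$ evaluated at $\nu_x=|\alpha_x|^2/\rho$. It is
diagonal, and it averages $W$ over variables $|\alpha_x|^2$ whose mean square
distance from $n_x$ is $n_x+2$. Therefore
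$W\ge\widetilde W-\tau N_S/4-C|S|$. For large $\rho$, the part of the
perturbation (\ref{HX}) on $S$ is also at least $-\tau N_S/4-C|S|$. The upper
symbols of $a$, $n$ and $n(n-1)$ are $\alpha$, $|\alpha|^2-1$ and
$|\alpha|^4-4|\alpha|^2+2$. Hence the upper symbol of $H+\tau N_S/2$ exceeds
the plain substitution $a_x\to\alpha_x$ in $H$ by at least
\[
\frac\tau4\sum_{x\in S}|\alpha_x|^2-\frac v\rho\sum_{\rm cut}n_x-C|S| .
\]
We apply the Berezin-Lieb inequality on $S$. Replacing $\alpha_x$ by
$|\alpha_x|$ can only increase the trace, since every term of its worldline
expansion becomes positive and none decreases in modulus. The first term
above contributes a Gaussian integral $(4T/\tau)^{|S|}$, so
\[
F(H_2)\ge\inf_\nu\Big[\rho\,\cE_S(\nu)+W(\nu)
+F\Big(H_\out(\nu)-\frac v\rho\sum_{\rm cut}n_x\Big)\Big]-C|S| .
\]
By (\ref{bdry}) and $f\le\cE_S$, the bracket is at least
$F_\out(\bar\nu)+\rho f_0-\varepsilon\rho|S|/2$. Together with (\ref{slice}),
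this proves (\ref{ld}) for $\rho\ge4C/\varepsilon$.

\medskip
We turn to the crystalline order, for which we take $X=\emptyset$. The
deviation of a bond from the two patterns is measured by the Lipschitz
function
\[
q_{xy}=\min\Big\{1,\ \min_\sigma\big[(\nu_x-\nu_x^\sigma)^2
+(\nu_y-\nu_y^\sigma)^2\big]\Big\}.
\]
For every $a>0$ there is $c>0$ with $e\ge c\,(q-a)_+$. Take $S=\Lambda$, so
that $F_\out=0$ and $F(H)\le0$ by (\ref{trial}). Apply (\ref{ld}) with
$f=c\sum(q_{xy}-a)_+$, $f_0=caL^d$ and $\varepsilon=ca/2$. All bonds are
equivalent, so $\av{q_{xy}}\le2a+o(1)$, and hence $\av{q_{xy}}\to0$ as
$\rho\to\infty$. Let $\sigma_x$ be the sign for which $\nu_x^\sigma$ is
nearest to $\nu_x$, with ties resolved as $+$. Using (\ref{mom}), we find
\begin{equation}\label{local}
\av{|\nu_x-\nu_x^{\sigma_x}|}\to0 .
\end{equation}
If $\kappa=1$, this is (\ref{dlro}).

For $\kappa<1$ we must still show that $P(\sigma_x\ne\sigma_y)\to0$ at all
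distances. We use a Peierls argument in which the wrong domain is translated
by one lattice step, as in Dobrushin's treatment of classical lattice gases
\cite{dobrushin}. The two minima of $e$ are nondegenerate, and $e$ grows
quadratically. So there are $c_0,C_0>0$ with
\begin{equation}\label{quad}
e(\nu_x,\nu_y)\ge c_0\,q_{xy},\qquad
\cE_S(\nu)\le C_0\sum_{x\in S}(\nu_x-\nu_x^+)^2 .
\end{equation}
Fix an integer $R\ge16\cdot3^dC_0/c_0$ and divide $\Lambda$ into a grid of
blocks with sides between $R$ and $2R$. Call a block \emph{bad} if the sum of
$q$ over the bonds touching it is at least
$q_0=\min\{1,(\nu_A-\nu_B)^2/4\}$. A \emph{wall} is a bond with
$\sigma_x\neq\sigma_y$. It has $q_{xy}\ge q_0$, so both its ends lie in bad
blocks. Join two bad blocks if their distance in the maximum norm is at most
$2R$. This defines clusters. The $R$-neighborhood of a cluster is connected
and meets no other cluster. A cluster is \emph{small} if it fits in a cube of
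side $L/2$, and we then assign to it a smallest enclosing cube. A
\emph{contour} is either one small cluster or the union of all the large
ones.

For each contour there is a function $\chi:\Lambda\to\{\pm1\}$ that changes
sign only across bonds inside the contour and equals $\sigma$ on its
$R$-neighborhood. To see this, consider the walls of a small cluster $D$.
Every plaquette contains an even number of them, and in each direction some
line around the torus avoids them. They are therefore the sign changes of a
function $\chi_D$, which we take to be $+1$ outside the cube of $D$. One of
$\pm\chi_D$ serves for the contour $D$. A large cluster cannot lie inside this
cube, so $\chi_D=1$ on its $R$-neighborhood. Thus $\sigma\prod_D\chi_D$ serves
for the union of the large clusters, and it is constant if there are none. In
particular, $\sigma_x\ne\sigma_y$ requires a large cluster, or a small one
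whose cube contains $x$ or $y$.

Consider a contour of $M$ blocks. The rest of its $R$-neighborhood lies in at
most $3^dM$ good blocks. So for some $1\le j\le R$, the sites at distance
exactly $j$ from the contour satisfy
\begin{equation}\label{layer}
\sum_y(\nu_y-\nu_y^{\sigma_y})^2\le3^dMq_0/R .
\end{equation}
Let $S$ be the set of sites at distance at most $j$. Then $|S|\le(4R)^dM$, the
boundary $\partial S$ lies in the layer (\ref{layer}), and
\[
f\equiv c_0\sum_{\av{xy}\subset S}q_{xy}\ \ge\ f_0\equiv c_0q_0M/2 .
\]
On $\partial S$ we have $\nu_y\le\nu_A+1$. Round these values down to
multiples $\bar\nu_y$ of $\delta$.

The complement of $S$ splits into sets $O_\pm$ on which $\chi=\pm1$. They are
at least five lattice steps apart, and $\sigma=\pm1$ on the sites of
$\partial S$ adjacent to $O_\pm$. Translate $O_-$, with its boundary values
$\bar\nu$, by one step. The two parts and their boundaries remain disjoint, so
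$F_\out(\bar\nu)$ is unchanged, while the translation carries $\nu^-$ into
$\nu^+$. Put $\nu^+$ on all the remaining sites. Applying (\ref{trial}) to this
new arrangement, and using (\ref{quad}) and (\ref{layer}), gives
\begin{equation}\label{shift}
F(H)\le F_\out(\bar\nu)+2C_0\rho\big(3^dMq_0/R+\delta^2|S|\big).
\end{equation}
Choose $\varepsilon$, and then decrease $\delta$ if necessary, so that
$(\varepsilon+2C_0\delta^2)(4R)^d\le c_0q_0/8$. Equations (\ref{ld}) and
(\ref{shift}) then bound the probability of the contour, for given $j$ and
$\bar\nu$, by $e^{-\tau\rho c_0q_0M/4}$.

There are at most $C^M$ choices of $j$ and $\bar\nu$. A cluster of $M$ blocks
fits in a cube of side $4RM$, so at most $C^M$ small clusters have a given
site in their cube. A large cluster has at least $L/(8R)$ blocks, so the
number of its positions is also at most exponential in its size. There are
thus at most $C^M$ unions of large clusters with $M$ blocks in total. Summing
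over $M$ gives $P(\sigma_x\ne\sigma_y)\le Ce^{-c\rho}$ for large $\rho$. With
(\ref{local}), this proves (\ref{dlro}).

\medskip
For phase coherence we need to know that a site is rarely close to empty,
even when the perturbation (\ref{HX}) favors this:
\begin{equation}\label{neg}
\av{(n_x+1)^{-1}}_{H_X}\to0\quad\text{as }\rho\to\infty .
\end{equation}
Let $S$ be a fixed cube centered at $x$, so large that the top eigenvalue of
the adjacency matrix of $S\setminus\partial S$ exceeds $-\mu$. A minimizer of
$\cE_S$ with given boundary values has $\nu_x>0$. Indeed, an empty interior
site next to an occupied one gains energy at first order in $\sqrt\nu$. So
$\nu_x=0$ would force $\nu=0$ on the interior and its neighbors. Taking
$\sqrt\nu$ to be a small multiple of the top eigenvector would then lower the
energy.

Now fix $K_1$. By compactness there is $\Delta>0$ such that every
$\bar\nu\in[0,K_1]^S$ with $\bar\nu_x=0$ lies at least $\Delta$ above the
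minimum of $\cE_S$ with its boundary values. By (\ref{trial}),
$F(H_X)\le F_\out(\bar\nu)+\rho(\cE_S(\bar\nu)-\Delta)$. Apply (\ref{ld}) with
\[
f=\cE_S(\bar\nu)-\Delta/4-K\|\nu-\bar\nu\|_1,\qquad
f_0=\cE_S(\bar\nu)-\Delta/2,\qquad\varepsilon=\Delta/(4|S|).
\]
Here $f\le\cE_S$ for large $K$, because $\cE_S$ is continuous and nonnegative.
We find that a ball of fixed radius around $\bar\nu$ has probability at most
$e^{-\tau\rho\Delta/4}$. Finitely many such balls cover
$\{\nu\in[0,K_1]^S:\nu_x\le c\}$ for some $c>0$. By (\ref{mom}), the
probability that $\nu\notin[0,K_1]^S$ is at most $C/K_1^2$. Letting
$\rho\to\infty$ and then $K_1\to\infty$ proves (\ref{neg}). With (\ref{pb})
and (\ref{mom}), it follows that for $\rho\ge\rho_0(g,\lambda)$
\begin{equation}\label{cost}
F(H)-F(H_X)\le(Cg+1)|X| ,
\end{equation}
where $C$ does not depend on $g$ or $\lambda$.

\medskip
We now construct the worldline to be inserted. Let $y=x+\ell\mathbf e_1$ with
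$1\le\ell\le L/2$. Following the multiscale idea of Ref.~\cite{bpp}, define
\begin{equation}\label{xi}
\xi_k=\frac1{60}\sum_{j\ge0}\sum_i2^{-j/4}\,\zeta_{ji}\,
\big(2^j-|k-i2^j|\big)_+ ,\qquad 0\le k\le\ell .
\end{equation}
The sum includes only the tent functions supported in $[0,\ell]$, and the
$\zeta_{ji}$ are independent and uniform in $[-1,1]^2$. Then
$\xi_0=\xi_\ell=0$, and each component changes by less than $1/4$ per step.
Let $Y_k$ be the componentwise integer part of $\xi_k$, regarded as a vector
in the last two lattice directions. For two independent copies $Y$ and $Y'$,
let $\cN$ count the \emph{encounters}, that is, the $k$ with
$|Y_k-Y'_k|_\infty\le10$. Since $|\xi_k|_\infty\le L/16$, the periodic boundary
creates no further encounters.

Let $k<k'\le\ell/2$ with $2^{j+1}\le k'-k<2^{j+2}$. The tent of scale $j$
centered nearest to $k'$ is supported in $[k,\ell]$, and its value at $k'$ is
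at least $2^{j-1}$. Its coefficient therefore spreads $\xi_{k'}$ uniformly over
a square of side at least $c\,2^{3j/4}$, without affecting the path up to $k$.
Given both paths up to $k$, an encounter at $k'$ thus has probability at most
$C(k'-k)^{-3/2}$, a bound that is trivial for $k'-k=1$. This is summable, so
the number $\cN_1$ of encounters with $1\le k\le\ell/2$ obeys
$\mathbb E\binom{\cN_1}r\le C^r$. Hence
$\mathbb E(1+a)^{\cN_1}\le(1-Ca)^{-1}$ for small $a>0$. The other half of the
path is treated in the same way, backwards from $\ell$. The Cauchy-Schwarz
inequality gives
\begin{equation}\label{eit}
\mathbb E\,e^{a\cN}\le1+Ca\quad\text{for small $a>0$, uniformly in $\ell$.}
\end{equation}

Fix a small $\theta_0$, and divide the time circle into at least four slots of
equal length $\theta\in[\theta_0/2,\theta_0]$. The constants $C$ below do not
depend on $\theta_0$. The \emph{route} $\gamma$ runs from $x$ to $y$ through
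the points $x+k\mathbf e_1+Y_k$. Its $k$th stage takes three slots. The first
is used for a step along $\mathbf e_1$, and the other two for the changes, if
any, of the two components of $Y$. Assigning to each of the $|\gamma|$ actual
steps a time in its slot produces a worldline $\Gamma$ of duration
$3\ell\theta$. We wind it around the time circle, and write $\Gamma(s)$ for the
set of sites it occupies at time $s$. Different windings visit disjoint sets
of sites during any one slot. For $d\ge3$ this holds because the first
coordinate advances in every stage. For $d=2$ there is no second winding,
because $\beta\ge L$.

Let $b_x=(n_x+1)^{-1/2}a_x$. This operator lowers $n_x$ with amplitude one,
so $b_xb_x^\dagger=1$. With $s_*=3\ell\theta$ modulo $\beta$, define
\begin{equation}\label{G}
G=Z^{-1}\Tr\big(e^{-(\beta-s_*)H}\,b_y\,e^{-s_*H}\,b_x^\dagger\big).
\end{equation}
Then $ZG$ is the total weight (\ref{w}) of the \emph{open} trajectories, in
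which a particle appears at $x$ at time $0$ and one disappears at $y$ at time
$s_*$. Adding $\Gamma$ to a closed trajectory always gives an open one. Draw
the closed trajectory from $w/Z$ and the step times uniformly. The resulting
open trajectory has the probability density
\[
\pi_\gamma(\omega)=\frac1{Z\,\theta^{|\gamma|}}\sum_\Gamma w(\omega-\Gamma).
\]
The sum selects, for each step of $\gamma$, a jump of $\omega$ on the same
directed bond and in the same slot. Terms with a negative occupation are zero.
Since $\int d\omega\,\mathbb E\pi_\gamma=1$, the Cauchy-Schwarz inequality gives
$1\le ZG\int d\omega\,(\mathbb E\pi_\gamma)^2/w$. In terms of two independent
routes, this reads
\begin{equation}\label{cs}
\frac1G\le\mathbb E\,I(\gamma,\gamma'),\qquad
I=\frac1{Z\,\theta^{|\gamma|+|\gamma'|}}\int d\omega\sum_{\Gamma,\Gamma'}
\frac{w(\omega-\Gamma)\,w(\omega-\Gamma')}{w(\omega)} .
\end{equation}

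We claim that only the encounters can make $I$ larger than one. For each slot
$i$ of the circle, let $X_i$ be the set of sites within one lattice step of
both a site visited by $\gamma$ and a site visited by $\gamma'$ during that
slot. Suppose that stages $k$ of $\gamma$ and $k'$ of $\gamma'$ contribute such
a site. Then $|k-k'|\le3$ for $d\ge3$, by comparing first coordinates, and
$k=k'$ for $d=2$. In both cases $k$ is an encounter, so
\begin{equation}\label{XN}
\sum_i|X_i|\le C\cN .
\end{equation}
Let $\mathcal J$ be the set of steps that the two routes make on the same
directed bond in the same slot. Its size is at most $\sum_i|X_i|$. We split
the sum in (\ref{cs}) according to the subset $J\subset\mathcal J$ on which
$\Gamma$ and $\Gamma'$ select the \emph{same} jump. The time of each selected
jump becomes an integration variable in its slot. For fixed values of these
times, we describe $\omega$ by
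\[
m(s)=n(s)-1_{\Gamma(s)\cup\Gamma'(s)} ,
\]
where $1_D$ places one particle on each site of $D$. A term is nonzero exactly
when $m\ge0$. The trajectory $m$ makes all the unselected jumps of $\omega$.
It is unchanged at the jumps in $J$ and at the two ends of the worldlines. At
a jump selected only once, it changes by a prescribed vector. These vectors do
not depend on the times of the jumps in $J$, because the steps of one route in
one slot are disjoint.

We bound the ratio of weights in (\ref{cs}) factor by factor. Consider one end
$u$ of a jump, and let $r$ be the larger of the values of $n_u$ before and
after it. An unselected jump contributes $\sqrt r$, $\sqrt{r-1}$ or
$(r-1)/\sqrt r$, according as $u$ lies on neither, one or both of the
worldlines. Since $(r-1)/\sqrt r\le\sqrt{r-1}$, this never exceeds the factor
that (\ref{w}) assigns to $m$. A jump selected once contributes at most $1$. A
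jump in $J$ contributes $1/\sqrt r=(m_u+1)^{-1/2}$. For the diagonal energy,
let $N_b$ be the number of bonds joining $\Gamma\setminus\Gamma'$ to
$\Gamma'\setminus\Gamma$. Since $E$ is quadratic, at every time in slot $i$
\begin{align}
E(n-1_\Gamma)+E(n-1_{\Gamma'})-E(n)
&=E(m)-VN_b-\big[E(n)-E(n-1_{\Gamma\cap\Gamma'})\big]\nonumber\\
&\ge E(m)-g\sum_{u\in X_i}(1+m_u/\rho),\label{diag}
\end{align}
with $g$ depending only on $d,v,\mu$.

After these bounds, the time of a jump $u\to u'$ in $J$ appears only in its
own factor. That jump carries two of the factors $1/\theta$ in (\ref{cs}) but
only one integral. Using $a\le e^a$, we have
\begin{equation}\label{joint}
\frac1{\theta^2}\int_{\rm slot}\frac{ds}{\sqrt{(m_u+1)(m_{u'}+1)}}
\le\theta\,\exp\Big[\frac1{\theta^3}\int_{\rm slot}
\Big(\frac1{m_u+1}+\frac1{m_{u'}+1}\Big)ds\Big].
\end{equation}
Every other selected time is simply averaged over its slot. By (\ref{diag})
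and (\ref{joint}), the sum over $m$ is at most
$\theta^{|J|}e^{g\theta\sum_i|X_i|}$ times the trace of a time-ordered
evolution. The Hamiltonian in slot $i$ is $H_{X_i}$, with
$\lambda=8/\theta_0^3$. The prescribed changes of $m$ insert products of $b$
and $b^\dagger$, which have norm at most one. By (\ref{holder}) and
(\ref{cost}), the trace is at most $Z\,e^{C\theta\sum_i|X_i|}$ for large
$\rho$. Summing over $J$ and using (\ref{XN}) proves the claim:
\[
I(\gamma,\gamma')\le(1+\theta)^{|\mathcal J|}\,e^{C\theta\sum_i|X_i|}
\le e^{C\theta\cN}.
\]
Equations (\ref{eit}) and (\ref{cs}) now give $G\ge1-C\theta_0$ for
$\rho\ge\rho_0(\theta_0)$, at every separation $\ell$.

Finally, we pass to equal times. The form
$(A,B)_s=Z^{-1}\Tr(e^{-(\beta-s)H}A^\dagger e^{-sH}B)$ is nonnegative, and
$(A,A)_s$ is convex in $s$. With $A_\pm=b_x^\dagger\pm b_y^\dagger$,
\[
4G=(A_+,A_+)_{s_*}-(A_-,A_-)_{s_*}
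\le\max\big\{\av{A_+^\dagger A_+},\av{A_+A_+^\dagger}\big\}
\le2+2\av{b_x^\dagger b_y}.
\]
Hence $\av{A_-^\dagger A_-}=2-2\av{b_x^\dagger b_y}\le C\theta_0$ for two sites
on a common lattice line. Any two sites are joined by at most $d$ such moves.
The triangle inequality for the norm $\av{A^\dagger A}^{1/2}$ extends the bound
to all $x\ne y$. Now
$a_x^\dagger a_y=b_x^\dagger b_y\sqrt{(n_x+1)n_y}$, so the Cauchy-Schwarz
inequality and (\ref{mom}) give
\[
\big|\,U\av{a_x^\dagger a_y}-\av{\sqrt{\nu_x\nu_y}}\,\big|
\le C\sqrt{\theta_0}+C\sqrt U .
\]
This is trivially true for $x=y$ as well. By (\ref{dlro}) the two sites follow
a common pattern, and by translation invariance each pattern has probability
tending to $1/2$. With (\ref{mom}), it follows that
$\av{\sqrt{\nu_x\nu_y}}\to\frac12\sum_\sigma\sqrt{\nu_x^\sigma\nu_y^\sigma}$.
Choosing first $\theta_0$ and then $U$ small proves (\ref{odlro}) and
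completes the proof.

\medskip
For experiments, the result applies to lattices with many weakly interacting
atoms per site. In the SS the filling is $N/L^d\simeq\mu/(2U)$, so (\ref{ss})
becomes $(2dV-U)N/L^d>2dt$. Time-of-flight images measure the two peaks in
(\ref{obs}), and site-resolved images measure the imbalance. Eliminating
$\kappa$ shows that the imbalance approaches
$2\sqrt{n(0)\,n(\mathbf Q)}/N$, a relation that can be tested without knowing
the couplings.

The proof gives no useful numerical value for $U_0$. It therefore does not
reach the SS near the first CDW lobes, where the filling is of order one
\cite{kps,qmc}. Outside the region (\ref{ss}) it shows that any modulation
vanishes as $U\to0$, and not that it is exactly zero at fixed $U$. We have not
derived the superfluid stiffness or the excitation spectra, and we have not
included the dipolar tail of the interaction.

In conclusion, the eBHM has a supersolid ground state in every dimension
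$d\ge2$, and this phase survives at positive temperature for $d\ge3$. At large
filling, the mean-field boundary (\ref{ss}) and the order parameters
(\ref{obs}) are correct at leading order, uniformly in the size of the system.
The coherence argument needs only positive worldline weights and the local
bound (\ref{cost}), so it may also be useful for other modulated phases of
lattice bosons.

\end{document}
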